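# Counting bound states in the plane: the sharp constant for small exponents and the exact range of Weyl's law

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove three results on $-\Delta-V$ in $\mathbb R^2$. First, for all small $\gamma>0$, the number of eigenvalues below $-E$ is at most $L^{(1)}_\gamma E^{-\gamma}\int V^{1+\gamma}$, where $L^{(1)}_\gamma$ is the one-bound-state constant. This is sharp. Second, the Lieb–Thirring constant satisfies $L_\gamma=(1+O(\gamma))L^{(1)}_\gamma$. Third, we characterize by an explicit integral all $V\ge0$ for which the number of bound states of $-\Delta-\alpha V$ is $O(\alpha)$, and all those for which Weyl's law holds.

## 1. Introduction

Let $0\le V\in L^1_{\rm loc}(\mathbb R^2)$. The number $N(V)$ of negative eigenvalues of $-\Delta-V$ is understood as the supremum of the dimensions of subspaces of $C_c^\infty$ on which $\int(|\nabla u|^2-Vu^2)$ is negative definite.

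The Cwikel–Lieb–Rozenblum (CLR) bound $N(V)\le C\int V^{d/2}$ fails for $d=2$. Molchanov and Vainberg [MV] studied what survives. They sought bounds on $N(\alpha V)$ of first order in $\alpha$, and Lieb–Thirring bounds as the exponent tends to zero. We give sharp results on both questions.

### 1.1 Sharp constants

For $V\in L^{1+\gamma}$, let $-E_1\le -E_2\le\dots$ be the negative eigenvalues. Let $L_\gamma$ and $L^{(1)}_\gamma$ be the best constants in
$$\sum_jE_j^\gamma\le L_\gamma\int V^{1+\gamma},\qquad E_1^\gamma\le L_\gamma^{(1)}\int V^{1+\gamma}.$$
For $0<\gamma\le1$, the conjecture of Lieb and Thirring [LT] says that $L_\gamma=L_\gamma^{(1)}$. This equality fails for $\gamma>1$ [FGL].

Sharp Lieb–Thirring constants are known for $\gamma\ge3/2$ in all dimensions [LW], and now in dimension one [HLT, RS, O]. None is known for $d\ge2$ and $\gamma<3/2$. Baur [B] recently proved that, as $\gamma\to0$,
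$$L^{(1)}_\gamma=\frac1{4\pi e}\Big(\frac1\gamma+\log\frac1\gamma\Big)+O(1),\qquad L_\gamma\le(e+o(1))L^{(1)}_\gamma ,\tag{1.1}$$
and posed the problem of closing the gap of a factor $e$.

**Theorem 1 (sharp CLR inequality in the plane).** *There is $\gamma_0>0$ such that for $0<\gamma\le\gamma_0$, $0\le V\in L^{1+\gamma}(\mathbb R^2)$ and $E>0$,*
$$\#\{j:E_j\ge E\}\le L^{(1)}_\gamma E^{-\gamma}\int V^{1+\gamma}.$$
*Equivalently, $nE_n^\gamma\le L_\gamma^{(1)}\int V^{1+\gamma}$ for every $n$.*

The constant is optimal for each $n$: take $n$ distant copies of a near-optimizer for $L^{(1)}_\gamma$. Lieb's heat kernel method gives this inequality only with an extra factor $1+o(1)$. To our knowledge, Theorem 1 is the first exact inequality of Lieb–Thirring type with $d\ge2$ and $\gamma<3/2$ that covers all potentials and arbitrarily many eigenvalues.

**Theorem 2.** *For $0<\gamma\le\gamma_0$ we have $L^{(1)}_\gamma\le L_\gamma\le(1+C\gamma)L^{(1)}_\gamma$. Hence, by (1.1),*
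$$L_\gamma=\frac1{4\pi e}\Big(\frac1\gamma+\log\frac1\gamma\Big)+O(1).$$

This solves Baur's problem. We do not prove the full conjecture $L_\gamma=L^{(1)}_\gamma$. Theorem 1 is its weak-type form, and Theorem 2 proves it up to a bounded additive error.

### 1.2 Weyl's law

For nice potentials,
$$N(\alpha V)=\frac{\alpha}{4\pi}\int V+o(\alpha),\qquad\alpha\to\infty.\tag{1.2}$$
One always has $N(V)\ge c\int V$ [GNY], so we may assume $V\in L^1$. Birman and Laptev [BL] found integrable potentials with $N(\alpha V)\asymp\alpha^s$ for any $s>1$, and others with linear growth that violate (1.2).

Sufficient conditions for $N(\alpha V)=O(\alpha)$ are due to Solomyak [So], Laptev and Solomyak [LS2], Grigor'yan and Nadirashvili [GN], and Shargorodsky [Sh]. Necessary and sufficient conditions were found for radial $V$ in [LS1]. The general characterization is stated as an open problem in [FL, LRS]. We solve it for all $V\ge0$.

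Identify $\mathbb R^2\cup\{\infty\}$ with the unit sphere, which has the chordal distance
$$\chi(x,y)=\frac{2|x-y|}{\sqrt{(1+|x|^2)(1+|y|^2)}}.$$
Put $\mu=V\,dx$. For $m>0$ define
$$\varrho(x,m)=\min\big(2,\ \inf\{r:\mu\{\chi(x,\cdot)\le r\}\ge m\}\big),\qquad \Lambda(x,m)=\log\frac{\varrho(x,2m)}{\varrho(x,m)}.$$
Thus $\Lambda$ measures how much a cap of mass $m$ must grow in order to double its mass. Set
$$\Psi(\alpha)=\int_{\mathbb R^2}\int_0^\infty \mathbf 1\Big\{\Lambda(x,m)\ge\max\Big(1,\frac1{\alpha m}\Big)\Big\}\,\frac{dm}{m^2}\,V(x)\,dx .$$

**Theorem 3.** *Let $0\le V\in L^1(\mathbb R^2)$.*

*(a) For $q\ge2$ put $\Theta(t)=\min(t^q,t^{1/2})$. Then for all $\alpha>0$,*
$$c\,\alpha\!\int\! V+c\,\Psi(c\alpha)\ \le\ N(\alpha V)\ \le\ 1+C_q\,\alpha\!\int\! V+C_q\int_0^\infty\Psi(\alpha/t)\,d\Theta(t).$$

*(b) For each $s\ge1$, $N(\alpha V)=O(\alpha^s)$ as $\alpha\to\infty$ if and only if $\Psi(\alpha)=O(\alpha^s)$.*

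*(c) Weyl's law (1.2) holds if and only if $\Psi(\alpha)=o(\alpha)$.*

### 1.3 Methods and conventions

Cutting the potential into pieces and imposing a few linear constraints on each is the method of Birman–Solomyak and Rozenblum (see [FLW]). For Theorems 1 and 2 we do this with a relative loss of only $O(\gamma)$, by estimating the interaction of the pieces in Hilbert–Schmidt norm. For the counting function, the remaining loss is quadratic in the interaction, and we beat it with a gain that is linear.

For Theorem 3 we use a square function of Dorronsoro's type to pass to a Hardy operator on a tree (compare [EHL]). The lower bound uses annular test functions, as in [GNY].

All functions are real. The letters $C,c$ denote positive absolute constants, which in Section 5 may depend on $q$. We write $n_+(A)$ for the number of positive eigenvalues of $A$, and $\|A\|_1$ for its trace norm.

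## 2. Decomposition of the potential

In Sections 2–4, $\gamma$ is small and $p=1+\gamma$. By min–max and monotone convergence we may assume that $V$ is bounded and compactly supported. For a Borel set $\Omega$ define its *mass* and its *cost* by
$$\sigma(\Omega)=\frac1{4\pi}\int_\Omega V,\qquad \kappa(\Omega)=L^{(1)}_\gamma\int_\Omega V^p .$$

Let $G_r(x)=2K_0(|x|/r)$ be the kernel of $4\pi(-\Delta+r^{-2})^{-1}$. We use these standard properties of the Bessel function $K_0$:
$$G_r(x)=2\log\frac r{|x|}+O(1)\quad(|x|\le6r),\qquad 0\le G_R-G_r\le2\log\frac Rr\quad(R\ge r),\tag{2.1}$$
$$|\nabla G_r(x)|\le C|x|^{-1}e^{-|x|/(2r)},\qquad|\nabla^2G_r(x)|\le C|x|^{-2},\tag{2.2}$$
$$ce^{-3|x|/2}\le G_1(x)\le C\big(1+\log_+|x|^{-1}\big)e^{-|x|}.\tag{2.3}$$

Let $T_r[\Omega]$ be the operator with kernel $G_r(x-z)$ on $L^2(\Omega,\sigma)$. By the Birman–Schwinger principle,
$$\#\{j:E_j>r^{-2}\}=n_+(T_r[\mathbb R^2]-1).$$
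The potential $V\mathbf 1_\Omega/\|T_r[\Omega]\|$ has $E_1=r^{-2}$, so the definition of $L^{(1)}_\gamma$ gives
$$\|T_r[\Omega]\|\le(r^{2\gamma}\kappa(\Omega))^{1/p}.\tag{2.4}$$

Suppose $\Omega$ lies in a disc of radius $2r$, and let $R^{2\gamma}=er^{2\gamma}$. Then $G_R(x-z)\ge1/(2\gamma)$ on $\Omega\times\Omega$. Testing $T_R[\Omega]$ on constants and using (2.4), we get
$$\sigma(\Omega)\le C\gamma\,(r^{2\gamma}\kappa(\Omega))^{1/p}.\tag{2.5}$$
Applied to the indicator function of the unit disc, this also shows that $L^{(1)}_\gamma\ge c/\gamma$.

We shall fix a small absolute constant $\delta$, then a large absolute constant $M$, and then take $\gamma$ small. In Sections 2 and 3 the constants $C$ do not depend on $\delta$ or $M$.

Put $\theta=1-M\gamma$. Call $\Omega$ *$r$-light* if
$$r^{2\gamma}\kappa(\Omega\cap B(y,r))\le\theta\quad\text{for all }y .$$
Such a set is also $s$-light for $s\le r$. By (2.5) it satisfies
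$$\sigma(\Omega\cap B(y,d))\le C\gamma(1+d/r)^2.\tag{2.6}$$

**Lemma 1.** *If $\Omega$ is $r$-light, then $\|T_r[\Omega]\|\le1-M\gamma/2+C\gamma$.*

*Proof.* Take a randomly translated grid of squares $Q$ of side $r$. By (2.4), the operator $\bigoplus_QT_r[\Omega\cap Q]$ has norm at most $\theta^{1/p}\le1-M\gamma/2$.

Two points $x,z$ lie in different squares with probability at most $2|x-z|/r$. So the expectation of this operator differs from $T_r[\Omega]$ by a kernel bounded by $Ce^{-|x-z|/(2r)}$. By (2.6) and Schur's test, this kernel has norm at most $C\gamma$. ∎

**The pieces.** Start with $\Omega_0=\mathbb R^2$. As long as $\kappa(\Omega_{k-1})>0$, let $r_k$ be the largest $r$ for which $\Omega_{k-1}$ is $r$-light. Choose $y_k$ with
$$r_k^{2\gamma}\kappa(\Omega_{k-1}\cap B(y_k,r_k))=\theta.$$
By (2.6) and averaging over the radius, there is $\rho_k\in[r_k,2r_k]$ such that $B_k=B(y_k,\rho_k)$ and $A_k=\Omega_{k-1}\cap B_k$ satisfy
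$$\int_{A_k}\log^2\frac{4r_k}{\rho_k-|x-y_k|}\,d\sigma(x)\le C\gamma.\tag{2.7}$$
Put $\Omega_k=\Omega_{k-1}\setminus B_k$. The radii $r_k$ are nondecreasing, the pieces $A_k$ are disjoint, and
$$\kappa_k:=\kappa(A_k)\ge\theta r_k^{-2\gamma},\qquad\sigma(A_k)\le C\gamma.\tag{2.8}$$
Call $A_k$ *simple* if $r_k^{2\gamma}\kappa_k\le1+\delta$.

Fix $R>0$. By (2.8), only finitely many pieces $A_1,\dots,A_m$ have $r_k\le R$. The remainder $A_\infty=\Omega_m$ is $R$-light.

Let $T_{kj}$, for $k,j\in\{1,\dots,m,\infty\}$, be the blocks of $T_R[\mathbb R^2]$ with respect to this partition. For $k\le m$, let $\Pi_k$ be the projection onto the functions of mean zero in $L^2(A_k,\sigma)$. Put $\Pi_\infty=1$.

**Lemma 2 (gaps).** *If $\delta$ is small and $M$ is large, then $\Pi_kT_{kk}\Pi_k\le1-g_k$. Here $g_k=\delta$ for simple pieces, and $g_k=M\gamma/4$ for the other pieces and for $k=\infty$.*

*Proof.* Lemma 1 covers $k=\infty$. Let $k\le m$, and let $f$ be a unit vector of mean zero on $A_k$. By (2.1), $G_R-G_{r_k}$ is a constant plus $O(1)$ on $A_k-A_k$. Hence
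$$\langle f,T_{kk}f\rangle\le\langle f,T_{r_k}[A_k]f\rangle+C\gamma .$$
Lemma 1 now gives the gap $M\gamma/4$.

Suppose $A_k$ is simple. It suffices to show that $\langle f,T_{r_k}[A_k]f\rangle\le1-2\delta$. Put $\kappa^\pm=r_k^{2\gamma}\kappa(\{\pm f>0\})$. We may assume $\kappa^-\le\kappa^+$.

If $\kappa^-\ge5\delta$, then both $\kappa^\pm\le1-4\delta$. The cross term between the positive and negative parts of $f$ is nonpositive. So (2.4) gives the bound $(1-4\delta)^{1/p}\le1-2\delta$.

If $\kappa^-<5\delta$, then by (2.5),
$$\Big(\int|f|\,d\sigma\Big)^2=4\Big(\int_{f<0}|f|\,d\sigma\Big)^2\le C\gamma\delta^{1/2}.$$
Let $s^{2\gamma}=r_k^{2\gamma}/e$, so that $0\le G_{r_k}-G_s\le1/\gamma$. By (2.4) at scale $s$,
$$\langle f,T_{r_k}[A_k]f\rangle\le\Big(\frac{1+\delta}e\Big)^{1/p}+C\delta^{1/2}\le1-2\delta.\qquad∎$$

**Lemma 3 (interactions).** *For each $k\le m$,*
$$\sum_{j>k}\|\Pi_kT_{kj}\Pi_j\|_{\rm HS}^2\le C\gamma^2,$$
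*where the sum includes $j=\infty$.*

*Proof.* For $z\notin B_k$ put $h_z=\Pi_kG_R(\cdot-z)\in L^2(A_k,\sigma)$ and $d=|z-y_k|\ge r_k$. We claim that
$$\|h_z\|^2\le C\gamma\,(r_k/d)^2e^{-d/R}.\tag{2.9}$$
Recall that $\Pi_k$ annihilates constants. For $d\le4r_k$, subtract $2\log(R/r_k)$ and use (2.1), (2.7) and $|x-z|\ge\rho_k-|x-y_k|$. For $d>4r_k$, subtract $G_R(y_k-z)$ and use (2.2). This proves (2.9).

The $j$th term of the sum is at most $\int_{A_j}\|h_z-v_j\|^2d\sigma(z)$, where $v_\infty=0$ and $v_j$ is arbitrary for $j\le m$. We choose $v_j$ as follows.

- If $|y_j-y_k|\ge10r_j$, take $v_j=h_{y_j}$. The bound on $\nabla^2G_R$ gives $\|h_z-v_j\|^2\le C\gamma r_k^2r_j^2/d^4$ on $A_j$.
- Otherwise take $v_j=0$, and note that $d\le12r_j$ on $A_j$.

Write $r(z)=r_j$ on $A_j$ and $r(z)=R$ on $A_\infty$. Together with (2.9), these choices bound the sum by
$$C\gamma\int_{\Omega_k}\frac{r_k^2}{d^2}\min\Big(1,\frac{r(z)}d\Big)^2d\sigma(z).$$

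Consider the shell $2^nr_k\le d<2^{n+1}r_k$. For $0\le l\le n$, the set $\{r(z)\ge2^lr_k\}$ is $2^lr_k$-light. By (2.6), its part in the shell has mass at most $C\gamma4^{n-l}$. So the shell contributes at most $C\gamma^2(n+1)4^{-n}$. Now sum over $n\ge0$. ∎

## 3. Proof of Theorem 2

Let $g$ be an operator equal to a constant $g_a>0$ on each of finitely many orthogonal blocks. Let $O$ be self-adjoint with zero diagonal blocks. Then
$$n_+(O-g)=n_+(g^{-1/2}Og^{-1/2}-1)\le\sum_{a\ne b}\frac{\|O_{ab}\|^2_{\rm HS}}{g_ag_b}.\tag{3.1}$$

All the gaps in Lemma 2 are at least $M\gamma/4$. So Lemma 3 gives
$$2\sum_{j>k}\frac{\|\Pi_kT_{kj}\Pi_j\|^2_{\rm HS}}{g_kg_j}\le\frac{C\gamma}{Mg_k}\le\varepsilon_k:=\begin{cases}\gamma,&A_k\text{ simple},\\ \delta/8,&\text{otherwise},\end{cases}\tag{3.2}$$
provided $M$ is large enough. We now fix $M$.

Restrict $T_R[\mathbb R^2]-1$ to the range of $\bigoplus\Pi_k$, which has codimension $m$. By Lemma 2, (3.1) and (3.2),
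$$\#\{j:E_j>R^{-2}\}\le\sum_{k:\,r_k\le R}(1+\varepsilon_k).$$
Neither the pieces nor the numbers $\varepsilon_k$ depend on $R$. Integrating in the variable $R^{-2\gamma}$, we obtain
$$\sum_jE_j^\gamma\le\sum_k(1+\varepsilon_k)r_k^{-2\gamma}\le\frac{1+\gamma}{1-M\gamma}\sum_k\kappa_k\le\frac{1+\gamma}{1-M\gamma}\,L^{(1)}_\gamma\int V^{1+\gamma}.$$
The middle inequality uses (2.8) for simple pieces, and $r_k^{2\gamma}\kappa_k>1+\delta$ for the others. ∎

## 4. Proof of Theorem 1

By scaling and a limit in $E$, it suffices to prove
$$n_+(T_1[\mathbb R^2]-1)\le\kappa(\mathbb R^2).$$
We use the decomposition with $R=1$. Constants may now depend on the fixed numbers $\delta$ and $M$. For disjoint sets, write
$$H(A,A')=\iint_{A\times A'}G_1(x-z)^2\,d\sigma(x)\,d\sigma(z).$$

### Step 1. Critical pieces and their tails

Call a piece $A_i$, $i\le m$, *critical* if $\kappa_i<1+5\gamma$. Below, $i,j$ index critical pieces and $k\le m$ indexes noncritical ones.

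Critical pieces are simple. By (2.8), they have $r_i\ge r_*$ for an absolute constant $r_*\in(0,1)$, and $\kappa_i\ge\theta\ge7/8$. The union of $A_\infty$ and all critical pieces is $r_*$-light. In particular, each unit disc contains at most $C$ critical centres $y_i$, counted with multiplicity.

Let $D(z)$ be the distance from $z$ to the nearest critical centre, with $D=\infty$ if there is none. Split $A_\infty$ into
$$J=\{z\in A_\infty:V(z)<\gamma^2e^{-10D(z)}\},\qquad F=A_\infty\setminus J.$$
Partition $J$ into sets $J_i$ according to the nearest centre, and put $\hat A_i=A_i\cup J_i$.

On $F$ we have $V^\gamma\ge e^{-D}/2$. Since $L_\gamma^{(1)}\ge c/\gamma$, this gives
$$\int_Fe^{-D}d\sigma\le C\gamma\,\kappa(F).\tag{4.1}$$

The nonzero eigenvalues of $T_r[\Omega]$ are those of $(-\Delta+r^{-2})^{-1/2}V\mathbf 1_\Omega(-\Delta+r^{-2})^{-1/2}$. So for $r\le1$, replacing $A_i$ by $\hat A_i$ raises each eigenvalue by at most $\gamma^2$.

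Let $\lambda_i$ be the top eigenvalue of $T_1[\hat A_i]$, with unit eigenfunction $\phi_i\ge0$. By (2.4), $\lambda_i^p\le\kappa(\hat A_i)$. By Lemma 2, all the other eigenvalues are at most $1-\delta/2$.

### Step 2. Interactions

By (2.3), (2.7) and the bound on $V$ in $J_i$,
$$\int_{\hat A_i}G_1(x-z)^2d\sigma(x)\le C\gamma e^{-2|z-y_i|}\qquad(z\notin B_i).\tag{4.2}$$
We deduce three bounds:
$$H(\hat A_i,\hat A_j)\le C\gamma^2e^{-2|y_i-y_j|},\qquad\sum_iH(\hat A_i,F)\le C\gamma^2\kappa(F),\tag{4.3}$$
$$\sum_i\big\|\Pi_k\mathbf 1_{A_k}T_1[\mathbb R^2]\mathbf 1_{\hat A_i}\big\|_{\rm HS}^2\le C\gamma^2 .\tag{4.4}$$

For the first, take $i<j$. Then $\hat A_j$ avoids $B_i$, and $\int_{\hat A_j}e^{2|z-y_j|}d\sigma\le C\gamma$. Integrate (4.2) over $\hat A_j$.

For the second, use (4.1), (4.2) and $\sum_ie^{-2|z-y_i|}\le Ce^{-D(z)}$.

For (4.4), the terms with $i<k$ are bounded by integrating (4.2) over $A_k$. The terms with $i>k$ are bounded by integrating (2.9) over the $r_*$-light set $\bigcup_{i>k}\hat A_i$.

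### Step 3. Reduction to a finite matrix

Restrict to functions of mean zero on every noncritical piece. This costs one dimension for each such piece.

Write the resulting space as $\mathcal H_0\oplus\mathcal H_1$, where $\mathcal H_0$ is spanned by the $\phi_i$. The space $\mathcal H_1$ is the sum of the following blocks:

- $L^2(\hat A_i)\ominus\phi_i$, with gap $\delta/2$;
- $\operatorname{ran}\Pi_k$, with gap $g_k$;
- $L^2(F)$, with gap $M\gamma/4$.

Let $g$ be the operator on $\mathcal H_1$ given by these gaps. The restriction of $T_1[\mathbb R^2]-1$ has the form
$$\begin{pmatrix}X&W\\W^*&Z\end{pmatrix},\qquad Z\le O-g,$$
where $O$ is the block off-diagonal part of $Z$. By Cauchy–Schwarz, this operator is at most
$$(X+Y)\oplus(O-g/2),\qquad Y=2Wg^{-1}W^*\ge0 .$$

Put $S=\sum_{i\ne j}e^{-2|y_i-y_j|}$. By (3.1), (3.2), (4.3) and (4.4),
$$n_+(O-g/2)+3\operatorname{Tr}Y\le\sum_k\Big(4\varepsilon_k+\frac{C\gamma^2}{g_k}\Big)+C\gamma\,\kappa(F)+C\gamma^2S .$$
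For small $\gamma$, the $k$th summand is at most $5\gamma$ if $A_k$ is simple, and at most $\delta$ otherwise. In both cases it is at most $\kappa_k-1$. Therefore
$$n_+(T_1[\mathbb R^2]-1)\le\sum_k\kappa_k+\kappa(F)+n_+(X+Y)-3\operatorname{Tr}Y+C\gamma^2S.\tag{4.5}$$

### Step 4. A first-order gain

We have $X_{ii}=\lambda_i-1$. For $i\ne j$, (4.3) gives $0\le X_{ij}\le C\gamma e^{-|y_i-y_j|}$.

Call $i$ *weak* if $\lambda_i<3/4$, and let $n'$ be the number of weak indices. Define $\tilde X\ge X$ by replacing $X_{ii}$ with $-1/4$ for each weak $i$. Schur's test gives $\tilde X+Y\ge-1/3$.

For $t\ge-1/3$ we have
$$\mathbf 1\{t>0\}\le1+pt-|t|/2.$$
Apply this to the eigenvalues of $\tilde X+Y$, and use $\|\tilde X+Y\|_1\ge\|\tilde X\|_1-\operatorname{Tr}Y$. This gives
$$n_+(X+Y)\le\sum_i(1+p\tilde X_{ii})-\tfrac12\|\tilde X\|_1+3\operatorname{Tr}Y .$$
If $i$ is not weak, then $1+p\tilde X_{ii}\le\lambda_i^p\le\kappa(\hat A_i)$ by convexity. If $i$ is weak, then $1+p\tilde X_{ii}\le3/4\le\kappa(\hat A_i)-1/8$. Inserting this in (4.5), we obtain
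$$n_+(T_1[\mathbb R^2]-1)\le\kappa(\mathbb R^2)-\frac{n'}8-\frac12\|\tilde X\|_1+C\gamma^2S.\tag{4.6}$$

### Step 5. The gain absorbs the error

It remains to show that
$$\gamma S\le C\big(n'+\|\tilde X\|_1\big).\tag{4.7}$$
We may assume there are at least two critical pieces. Let $j(i)\ne i$ be the index of a centre nearest to $y_i$, and let $d_i=|y_i-y_{j(i)}|$. Then $S\le C\sum_ie^{-3d_i/2}$.

Each index has at most $C$ preimages under $i\mapsto j(i)$. Indeed, a point of the plane is a nearest neighbour of at most six other points, and the centres have bounded multiplicity.

Suppose $i$ is not weak, and let $s^{2\gamma}=1/e$. By (2.4) and Step 1, $\|T_s[\hat A_i]\|\le1/2$. So (2.1) gives
$$\tfrac34\le\lambda_i\le\tfrac12+\gamma^{-1}\Big(\int\phi_i\,d\sigma\Big)^2 .$$
Since $\sigma(J_i)\le C\gamma^2$, it follows that $\int_{A_i}\phi_i\,d\sigma\ge\sqrt\gamma/4$.

If neither $i$ nor $j(i)$ is weak, the lower bound in (2.3) now gives $X_{i,j(i)}\ge c\gamma e^{-3d_i/2}$. There are at most $Cn'$ other indices $i$. Finally,
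$$\sum_iX_{i,j(i)}\le C\|\tilde X\|_1,$$
because the $0$–$1$ matrix of the map $i\mapsto j(i)$ has norm at most $C$.

This proves (4.7). For small $\gamma$, (4.6) and (4.7) give Theorem 1. ∎

## 5. The upper bound in Theorem 3

The notation of Sections 2–4 is no longer in force. Put
$$\Phi(\alpha)=\int_0^\infty\Psi(\alpha/t)\,d\Theta(t)=\iint\mathbf 1\{\Lambda\ge1\}\,\Theta(\alpha m\Lambda)\,\frac{dm}{m^2}\,d\mu(x).$$

**Proposition 4.** *If $0\le U\le V$, then*
$$N(\alpha U)\le1+C\alpha\Big(\int U\int V\Big)^{1/2}+C\Phi(\alpha),$$
*where $\Phi$ is computed from $V$.*

*Proof.* One linear constraint makes $u$ have mean zero on the unit circle. Inversion in that circle preserves $\chi$ and the Dirichlet integral. So it suffices to treat $\nu=U\mathbf 1_{\{|x|<1\}}dx$ and prove the following claim.

*Let $\mathcal E$ be a finite-dimensional space of smooth functions with $\nabla u\in L^2$ and mean zero on the unit circle. Then $\alpha\int u^2d\nu\le\frac12\|\nabla u\|_2^2$ on a subspace of $\mathcal E$ of codimension at most $C\alpha(|\nu||\mu|)^{1/2}+C\Phi(\alpha)$.*

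Here $|\cdot|$ denotes total mass. Put $\delta=c_0/\alpha$, with $c_0$ a small absolute constant. We use the dyadic subsquares of $Q_0=\omega+[-4,4)^2$, where $\omega\in[-2,2]^2$ is chosen in Step 4.

**Step 1. A square function.** Fix an even $\varphi\in C_c^\infty$ with $\int\varphi=1$, and let $u_k=4^k\varphi(2^k\cdot)*u$. For a square $P$ of generation $k$, put
$$b_P=\sup_P|u_{k+1}-u_k|+4^{-k}\sup_P|\nabla^2u_k| .$$
For $P=Q_0$ add the term $\sup_{Q_0}|u_0|$, which is at most $C\|\nabla u\|_2$ by the Poincaré and trace inequalities. We claim that
$$\sum_Pb_P^2\le C\|\nabla u\|_2^2.\tag{5.1}$$

Both $u_{k+1}-u_k$ and the entries of $4^{-k}\nabla^2u_k$ have the form $w=4^kh(2^k\cdot)*u$, with $h\in C_c^\infty$ and $\hat h(\xi)=O(|\xi|^2)$. Sobolev's inequality gives
$$\sup_P|w|^2\le C\sum_{j=0}^24^{k(1-j)}\int_P|\nabla^jw|^2.$$
Sum over $P$. Then (5.1) follows from Plancherel's theorem and
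$$\sum_k4^k(1+4^{-k}|\xi|^2)^2|\hat h(2^{-k}\xi)|^2\le C|\xi|^2.$$

Choose $n$ so large that all squares of generation $n$ have $\nu$-mass at most $\delta$, and $\int|u-u_n|^2d\nu\le\delta\|\nabla u\|_2^2$ on $\mathcal E$. In Steps 1–3 we use only squares of generation at most $n$.

Let $R$ be a square of generation $k$. Suppose that $R=Q_0$, or that $u_k$ and $\nabla u_k$ vanish at the centre of $R$. Then telescoping gives
$$|u_n|\le C\sum_{P\subset R}b_P\mathbf 1_P\quad\text{on }R.\tag{5.2}$$

**Step 2. Stopping.** Examine the squares from generation $n$ up to generation $0$. When examining $P$, let $\tau$ be the restriction of $\nu$ to the complement of the squares already stopped. *Stop* $P$ if
$$\sum_{P'\subset P}\tau(P')^2>\delta\,\tau(P).$$
No square of generation $n$ is stopped. Let $P_1,\dots,P_K$ be the stopped squares, and let $\nu_i=\tau|_{P_i}$ at the moment when $P_i$ is stopped. The measures $\nu_i$ live on disjoint sets. The families $\mathcal T_i=\{P\subset P_i:\nu_i(P)>0\}$ are disjoint.

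We use the dual form of the dyadic Carleson embedding theorem: if $\sum_{P'\subset P}\tau(P')^2\le\delta\tau(P)$ for all $P\subset R$, then
$$\int_R\Big(\sum_{P\subset R}b_P\mathbf 1_P\Big)^2d\tau\le4\delta\sum_{P\subset R,\ \tau(P)>0}b_P^2 .$$
By construction, the hypothesis holds for $\tau=\nu_i$ and each child $R$ of $P_i$. It also holds for $\tau=\nu-\sum\nu_i$ and $R=Q_0$. Each $P$ occurs on the right in at most one of these cases.

Impose the three constraints required for (5.2) on every child of every $P_i$. On the resulting subspace, of codimension at most $12K$, (5.1) and (5.2) give
$$\alpha\int u^2d\nu\le C\alpha\delta\|\nabla u\|_2^2\le\tfrac12\|\nabla u\|_2^2.$$
It remains to bound $K$.

**Step 3. Chains.** Fix $\vartheta\in[1,2)$. For $m\in\vartheta2^{\mathbb Z}$, say that $P$ has *level* $m$ if $m\le\mu(P)<2m$.

A square has at most one child of its own level. Hence the squares of level $m$ split into nested chains $I$ whose top squares $Q_I$ are disjoint. Let $m_I$ be the level of $I$, let $|I|$ be its number of squares, and put $a_I=2m_I|I|/\delta$. We claim that
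$$K\le C\sum_I\Theta(a_I)\Big(\frac{\nu(Q_I)}{m_I}\Big)^{1/2}.\tag{5.3}$$

Put
$$t_{iI}=\frac{|I\cap\mathcal T_i|\,\nu_i(Q_I)}\delta,\qquad s_{iI}=t_{iI}^{1/2}\min(1,a_I)^{q-1/2}.$$
By disjointness and Cauchy–Schwarz, $\sum_it_{iI}^{1/2}\le(|I|\nu(Q_I)/\delta)^{1/2}$. So $\sum_is_{iI}$ is at most the $I$th summand in (5.3). It therefore suffices to show that $\sum_Is_{iI}\ge c$ for each $i$.

Fix $i$ and drop it from $t$ and $s$. Put $w_I=\nu_i(Q_I)/|\nu_i|$. The stopping condition implies $\sum_It_Iw_I>1$. Define $k=k(I)\in\mathbb Z$ by $2^k\le m_I/|\nu_i|<2^{k+1}$. Then
$$\sum_{k(I)=k}w_I\le1,\qquad w_I\le2^{k+2},\qquad a_I\ge t_I\max(1,2^k).$$

Choose $\epsilon$ with $\epsilon\sum_k2^{-|k|/q}=1/2$, and discard the chains with $t_I<\epsilon2^{-|k|/q}$. The remaining chains satisfy $\sum t_Iw_I>1/2$. If one of them has $t_I\ge1$, then $s_I\ge1$ and we are done. Otherwise there are two cases:

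- For $k\ge0$ we have $a_I\ge\epsilon$, so $s_I\ge\epsilon^qt_Iw_I$.
- For $k<0$ we have $s_I\ge t_I^q\ge\epsilon^q2^k\ge\epsilon^qt_Iw_I/4$.

Thus $\sum_Is_I\ge\epsilon^q/8$, which proves (5.3).

**Step 4. Averaging.** Let $\omega$ be uniformly distributed. Suppose $x$ lies in a dyadic square $P$ of level $m$ and side $\ell$, of any generation. Then
$$\varrho(x,m)\le3\ell,\qquad\operatorname{dist}(x,\partial P)\le C\varrho(x,2m).$$
The first bound holds because $\mu(P)\ge m$. The second holds because $P$ cannot contain a cap of mass $2m$.

By the first bound, at most $2\Lambda(x,m)+3$ such squares have $\ell\le\varrho(x,2m)$. Let $\zeta(x,m)$ be the number of larger ones. For a given $\ell$, the second bound has probability at most $C\varrho(x,2m)/\ell$. Hence $\mathbb P(\zeta\ge j)\le C2^{-j}$.

Let $I$ be a chain of level $m$, and let $x$ lie in its smallest square. Then $|I|\le2\Lambda+3+\zeta$, and so
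$$\Theta(a_I)\le C\,\mathbf 1\{\Lambda\ge1\}\Theta(\alpha m\Lambda)+C(1+\zeta)^q\,\Theta(\alpha m).$$
The smallest squares of the chains of level $m$ are disjoint and have $\mu$-mass in $[m,2m)$. Integrate over them and apply Cauchy–Schwarz to the second term. By (5.3),
$$K\le C\sum_{m\in\vartheta2^{\mathbb Z}}\frac1m\bigg[\int\mathbf 1\{\Lambda\ge1\}\Theta(\alpha m\Lambda)\,d\mu+\Theta(\alpha m)\Big(|\nu|\int(1+\zeta)^{2q}d\mu\Big)^{1/2}\bigg].$$

The right side does not depend on $n$. Average it over $\omega$, and over $\vartheta$ with respect to $d\vartheta/\vartheta$. Since $\int_0^\infty\Theta(\alpha m)m^{-2}dm=C\alpha$, the average is at most $C\Phi(\alpha)+C\alpha(|\nu||\mu|)^{1/2}$. Choose $\omega$ and $\vartheta$ for which the right side does not exceed its average. ∎

## 6. The lower bound and the proof of Theorem 3

Write $\mathfrak q(u)=\alpha\int u^2d\mu-\int|\nabla u|^2$. Lipschitz functions on the sphere and functions in $H^2(\mathbb R^2)$ are admissible test functions. Indeed, mollification and logarithmic cutoffs approximate them by $C_c^\infty$ functions in the norm $\|\nabla u\|_2+\|u\|_{L^2(\mu)}$.

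For $0<\eta\le\infty$, let $\Psi_\eta(\beta)$ be the part of the integral $\Psi(\beta)$ with $m\le\eta/\beta$.

**Lemma 5.** *There are absolute constants $A,c_1>0$ with the following property. Let $\alpha=A\beta$ and $0\le t<\Psi_\eta(\beta)$. Then there are $n\ge t/4$ Lipschitz functions $f_i$ on the sphere and a subspace $\mathcal C\subset\mathbb R^n$ with $\dim\mathcal C\ge c_1n$, such that*
$$\mathfrak q\Big(\sum a_if_i\Big)\ge|a|^2\quad(a\in\mathcal C),\qquad|\mathfrak q(f_i,u)|\le C\sqrt\eta\,\|u\|_\infty\quad(u\in H^2).$$

*Proof.* Let $S_m=\{x:\Lambda(x,m)\ge\max(1,1/(\beta m))\}$. By averaging over $\vartheta$, we find finitely many levels $m\in\vartheta2^{\mathbb Z}$ with $m\le\eta/\beta$ and $\sum_m\mu(S_m)/m>t$.

For each level, Besicovitch's theorem gives finitely many open caps
$$D_i=\{\chi(x_i,\cdot)<R_i\},\qquad x_i\in S_m,\quad R_i=\varrho(x_i,2m),$$
which have bounded overlap and cover at least half the mass of $S_m$. Each has mass at most $2m$. So the total number of caps is $n\ge t/4$.

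Let $m_i$ be the level of $D_i$ and let $\ell_i=1/(\beta m_i)$. Define
$$f_i=\ell_i^{-1/2}\min\Big(\ell_i,\ \log_+\frac{R_i}{\chi(x_i,\cdot)}\Big).$$
By conformal invariance, $\int|\nabla f_i|^2\le2\pi$. Since $\Lambda(x_i,m_i)\ge\max(1,\ell_i)$, we have $f_i=\ell_i^{1/2}$ on a cap of mass at least $m_i$.

The matrix $\Gamma_{ij}=\beta\int f_if_j\,d\mu$ therefore satisfies
$$\Gamma_{ii}\ge1,\qquad0\le\Gamma_{ij}\le\frac{\mu(D_i\cap D_j)}{\sqrt{m_im_j}}.$$
For fixed $j$ and a level $m\ge m_j$, bounded overlap gives $\sum_{m_i=m}\Gamma_{ij}^2\le Cm_j/m$. Hence $\operatorname{Tr}\Gamma^2\le C_0n$.

Let $n_1$ be the number of eigenvalues of $\Gamma$ that are at least $1/2$. Then
$$n\le\operatorname{Tr}\Gamma\le n/2+(n_1C_0n)^{1/2},$$
so $n_1\ge n/(4C_0)$.

The matrix $(\int\nabla f_i\cdot\nabla f_j)$ has trace at most $2\pi n$. So at most $n/(8C_0)$ of its eigenvalues exceed $16\pi C_0$. Intersecting the two spectral subspaces gives the first assertion, with $c_1=1/(8C_0)$ and $A=2+32\pi C_0$.

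For the second assertion, note that the spherical Laplacian of $\log\max(\chi(x_i,\cdot),R)$ is a measure of total mass zero that is bounded below by $-1/2$. Its total variation is thus at most $4\pi$. The function $\ell_i^{1/2}f_i$ is a difference of two such functions. Hence
$$|\mathfrak q(f_i,u)|\le\big(2\alpha m_i\ell_i^{1/2}+8\pi\ell_i^{-1/2}\big)\|u\|_\infty=(2A+8\pi)\sqrt{\beta m_i}\,\|u\|_\infty.\qquad∎$$

**Proof of (a).** The upper bound is Proposition 4 with $U=V$. The lower bound follows from Lemma 5 with $\eta=\infty$, together with $N(\alpha V)\ge c\alpha\int V$ from [GNY]. ∎

**Lemma 6.** *If $\Psi(\beta)<\infty$ for some $\beta>0$, then $\Psi$ vanishes near $0$.*

*Proof.* It suffices to show that $m\Lambda(x,m)$ is bounded. Suppose it tends to infinity along a sequence $(x,m)$. We have $\Lambda=0$ for $m>|\mu|$, and $\varrho(\cdot,m)$ is bounded below for each fixed $m$. So $m\to0$ and $\Lambda(x,m)\to\infty$ along the sequence.

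The function $\varrho(\cdot,m)$ is $1$-Lipschitz. So if $\chi(x,y)\le\varrho(x,m)$ and $m'\in[m/2,m]$, then far enough along the sequence,
$$\varrho(y,m')\le2\varrho(x,m),\qquad\varrho(y,4m')\ge\varrho(x,2m)/2.$$
Thus $\Lambda(y,m')+\Lambda(y,2m')\ge\Lambda(x,m)-2$. Eventually one of the points $(y,m')$, $(y,2m')$ belongs to the set defining $\Psi(\beta)$.

These $y$ have mass at least $m$, so the range $[m/2,2m]$ contributes at least $1/2$ to $\Psi(\beta)$. Infinitely many of these ranges are disjoint, which contradicts $\Psi(\beta)<\infty$. ∎

**Proof of (b).** Necessity follows from (a). Conversely, suppose $\Psi(\alpha)=O(\alpha^s)$. By Lemma 6 and monotonicity, $\Psi(\beta)/\beta^s$ is bounded on $(0,\infty)$. Apply (a) with $q=s+1$, for which $\int_0^\infty t^{-s}d\Theta(t)<\infty$. ∎

**Proof of (c).** We use the classical Weyl law (see [BL, FLW]): if $U\ge0$ is bounded and compactly supported and $\epsilon\ge0$, then $-\Delta-\alpha U$ has $\frac\alpha{4\pi}\int(U-\epsilon)_++o(\alpha)$ eigenvalues below $-\epsilon\alpha$. Below, $U\le V$ is such a function and $0<\epsilon<1$.

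*Sufficiency.* Suppose $\Psi(\alpha)=o(\alpha)$. By Lemma 6 and dominated convergence, $\Phi(\alpha)=o(\alpha)$. The variational principle and Proposition 4 give
$$N(\alpha V)\le N\Big(\frac{\alpha U}{1-\epsilon}\Big)+N\Big(\frac{\alpha(V-U)}\epsilon\Big)\le\frac{\alpha\int U}{4\pi(1-\epsilon)}+\frac{C\alpha}\epsilon\Big(\int(V-U)\int V\Big)^{1/2}+o(\alpha).$$
Divide by $\alpha$ and let $\alpha\to\infty$, then $U\uparrow V$, then $\epsilon\to0$. The matching lower bound follows from $N(\alpha V)\ge N(\alpha U)$.

*Necessity.* Assume (1.2). Then $\Psi$ is finite by (a). We show that the states from Lemma 5 are additional to the Weyl states.

Let $\mathcal W\subset H^2$ be the spectral subspace of $-\Delta-\alpha U$ below $-\epsilon\alpha$. For $u\in\mathcal W$,
$$\mathfrak q(u)\ge\epsilon\alpha\|u\|_2^2,\qquad\|\Delta u\|_2\le2\alpha\|U\|_\infty\|u\|_2 .$$
Agmon's inequality $\|u\|_\infty^2\le C\|u\|_2\|\Delta u\|_2$ then gives $\|u\|_\infty^2\le C_1\mathfrak q(u)$, where $C_1=C\|U\|_\infty/\epsilon$.

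Apply Lemma 5 with $\beta=\alpha/A$, and put $f_a=\sum a_if_i$. The nonnegative quadratic form
$$\mathfrak b(a)=\sup\{\mathfrak q(f_a,u)^2:\ u\in\mathcal W,\ \mathfrak q(u)\le1\}$$
on $\mathbb R^n$ has trace at most $CC_1\eta n$. Fix $\eta$, independently of $\alpha$, so that this is at most $c_1n/2$.

Then $\mathfrak b(a)<|a|^2\le\mathfrak q(f_a)$ for all nonzero $a$ in a subspace $\mathcal C'\subset\mathcal C$ of dimension at least $c_1n/2$. So $(a,u)\mapsto\mathfrak q(f_a+u)$ is positive definite on $\mathcal C'\times\mathcal W$. Hence
$$N(\alpha V)\ge\frac\alpha{4\pi}\int(U-\epsilon)_++\frac{c_1}8\Psi_\eta(\alpha/A)-o(\alpha).\tag{6.1}$$

By Lebesgue's differentiation theorem, $\Lambda(x,m)\to\frac12\log2<1$ as $m\to0$, for $\mu$-almost every $x$. Dominated convergence gives
$$\Psi(\beta)-\Psi_\eta(\beta)\le\beta\int_\eta^\infty\mu\{x:\Lambda(x,s/\beta)\ge1\}\,\frac{ds}{s^2}=o(\beta).$$
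So (6.1) holds with $\Psi$ in place of $\Psi_\eta$. Comparing it with (1.2), we get
$$\limsup_{\alpha\to\infty}\frac{\Psi(\alpha)}\alpha\le C\int\big(V-(U-\epsilon)_+\big).$$
The right side tends to zero as $U\uparrow V$ and $\epsilon\to0$. ∎
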